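\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dD}{\mathrm{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\mean}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\medskip\noindent #1)}
\DeclareMathOperator{\tr}{tr}
\newlist{stars}{itemize}{1}
\setlist[stars]{label={$\star$},leftmargin=0pt,itemindent=1em,itemsep=2pt,topsep=2pt}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

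\begin{document}

\title{Regularity of Darboux charts for contact structures:\\ the threshold is $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorems of Darboux and Gray state that contact structures have neither local invariants nor deformations. We prove that both hold in class $C^r$, with no loss of derivative, for every real $r>1$, and that both fail for $r=1$: a generic $C^1$ contact structure is nowhere quasisymmetric to the Heisenberg group. As a consequence, the strongly convex domains of class $C^2$, with their Kobayashi distance, fall into uncountably many quasi-isometry classes, while those of class $C^{2+\alpha}$ form a single one.
\end{abstract}

\section{Introduction}

Contact structures are a basic example of a geometry without local invariants. They arise on the boundaries of pseudoconvex domains and on the phase spaces of geodesic flows, and they are the simplest objects of sub-Riemannian geometry. General accounts are given in \cite{geiges,gromov}. In many situations, the structure at hand has only finitely many derivatives.

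A \emph{contact form} on a manifold of dimension $2n+1$ is a $1$-form $\theta$ of class $C^1$ such that $\theta\wedge(\dd\theta)^n$ does not vanish. Its kernel is a \emph{contact structure}. The model is the standard form $\theta_*$ of the Heisenberg group $\HH^n$. A \emph{Darboux chart} is a local diffeomorphism $F$ which solves
\begin{equation}\label{eq:darboux}
F^*\theta_*=\kappa\,\theta
\end{equation}
for some nowhere vanishing function $\kappa$. Darboux's theorem provides such charts when $\theta$ is smooth. Gray's theorem asserts that a smooth path of contact structures on a closed manifold is induced by an isotopy.

We ask for which $r\ge1$ these two theorems hold in class $C^r$. The endpoint $r=1$ is the regularity needed to state the contact condition. It is also the regularity of the contact structure on the boundary of a strictly pseudoconvex domain of class $C^2$. Some metric notions are needed to discuss this case.
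\begin{stars}
\item The \emph{Carnot--Carath\'eodory distance} $d_\theta$ between two points is the infimum of the lengths, for some Riemannian metric, of the curves tangent to $\ker\theta$ which join them. A Darboux chart of class $C^1$ is locally bi-Lipschitz for these distances.
\item An embedding of metric spaces is \emph{quasisymmetric} if it distorts ratios of distances in a controlled way (see \eqref{eq:qs}). Bi-Lipschitz maps are quasisymmetric.
\item A \emph{quasi-isometry} preserves distances up to a multiplicative and an additive constant, and its image is at bounded distance from every point. It is a \emph{rough isometry} if the multiplicative constant is $1$.
\end{stars}

The earlier results closest to our question are the following.
\begin{stars}
\item The usual proof of both theorems is the path method of J.~Moser \cite{gray,moser,geiges}. It integrates a vector field built from $\dd\theta$, which is only of class $C^{r-1}$. One derivative is lost when $r\ge2$, and the flow need not be defined when $r<2$.
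\item For volume forms and symplectic forms, the optimal H\"older regularity was found by B.~Dacorogna and J.~Moser \cite{dm}, S.~Bandyopadhyay and B.~Dacorogna \cite{bd}, and B.~Dacorogna and O.~Kneuss \cite{dk}. These results concern closed forms and non-integer exponents.
\item D.~Burago and B.~Kleiner \cite{bk} and C.~McMullen \cite{mcmullen} constructed positive densities, which may be taken continuous, that are not Jacobians of bi-Lipschitz maps. Stronger non-existence results for Jacobians are due to J.~Tak\'a\v{c} \cite{takac} and D.~Suragan \cite{suragan}. For continuous data, the linearised equation $\operatorname{div}v=f$ already lacks Lipschitz solutions \cite{mcmullen}.
\item Below $C^1$, S.~T\"ureli \cite{tureli} studied the Carnot--Carath\'eodory balls of continuous structures having a continuous exterior derivative. Gray's theorem fails for the $C^0$ contact structures of \cite[Theorem~C]{kmnw}.
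\item Z.~Balogh and M.~Bonk \cite{bb} proved that a bounded strictly pseudoconvex domain of class $C^2$ is Gromov hyperbolic for the Kobayashi distance, and described its boundary by $d_\theta$. F.~Bertrand and H.~Gaussier \cite{bg} gave examples of quasi-isometries between strongly convex domains. For the Hilbert distance, which is the real analogue, B.~Colbois and P.~Verovic \cite{cv} showed that every strongly convex domain of class $C^2$ is bi-Lipschitz to real hyperbolic space.
\end{stars}

To our knowledge, the question was open for contact structures, both at $r=1$ and without loss for $r>1$. We answer it for all $r$ and $n$.
\begin{stars}
\item We prove the theorems of Darboux and Gray in class $C^r$ for every real $r>1$, integers included (Theorem~\ref{thm:above}).
\item We show that, for a generic contact form of class $C^1$, no open set embeds quasisymmetrically into $\HH^n$ (Theorem~\ref{thm:endpoint}). In particular there is no Darboux chart of class $C^1$, and no bi-Lipschitz substitute for it.
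\item We obtain a function $u\in C^2(\RR^2)$ with $\Delta u>0$ such that $\det\dD\phi=\Delta u$ has no bi-Lipschitz solution (Corollary~\ref{cor:jac}). Unlike the general continuous density of \cite{bk,mcmullen}, this one is the divergence of a $C^1$ vector field.
\item We deduce that the complex analogue of the theorem of Colbois and Verovic is false. A generic strongly convex domain of class $C^2$ in $\CC^{n+1}$ is not quasi-isometric to the ball, whereas those of class $C^s$, $s>2$, are all roughly isometric to it (Theorem~\ref{thm:kob}).
\item We exhibit a purely non-linear obstruction. The linearisation of \eqref{eq:darboux} at a smooth form is solved algebraically, even in $C^1$. However, when the structure oscillates at finer and finer scales, the derivative of a chart has to follow a connection, and the curvature of this connection prevents it from staying in a compact set.
\end{stars}

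\section{Notations}

We fix $n\ge1$ and set $Q:=2n+2$. For $r=k+\alpha$ with $k$ an integer and $0\le\alpha<1$, $C^r$ is the usual space $C^k$ if $\alpha=0$, and $C^{k,\alpha}$ otherwise. Smooth means $C^\infty$. The letters $c$ and $C$ in inequalities denote positive constants that may change from line to line.

We denote by $\Sigma$ a closed connected manifold of dimension $2n+1$, embedded in a Euclidean space with coordinates $y^i$. A $1$-form $\theta$ on $\Sigma$ is extended by zero in the normal directions, so that $\theta=\sum_i\theta_i\,\dd y^i$ with functions $\theta_i$ as regular as $\theta$.

We identify $\RR^{2n}$ with $\CC^n$, and write $J$ for the multiplication by $i$. The space $\Sym$ of symmetric $2n\times2n$ matrices carries the scalar product $\tr(UV)$, and $|\cdot|$ is the Hilbert--Schmidt norm. For $M\in\Sym$, the matrix
\[
\Omega(M):=JM+MJ
\]
is antisymmetric and commutes with $J$. We set $M_*:=I/2$, so that $\Omega(M_*)=J$.

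Points of $\RR^{2n}\times\RR$ are written $p=(x,z)$. A \emph{potential} $u\in C^2(\RR^{2n})$ defines
\[
\theta_u:=\dd z+\langle J\nabla u(x),\dd x\rangle,\qquad
\dd\theta_u(v,v')=\langle\Omega(\dD^2u)v,v'\rangle .
\]
The kernel of $\theta_u$ is spanned by the divergence-free vector fields $X_v:=\partial_v-\langle J\nabla u,v\rangle\partial_z$, $v\in\RR^{2n}$. It is the complex tangent bundle of the hypersurface $\{\operatorname{Im}w=u(x)\}$ of $\CC^{n+1}$, with $z=\operatorname{Re}w$. The Heisenberg group corresponds to $u_*:=|x|^2/4$ and $\theta_*:=\theta_{u_*}$. Its left-invariant Carnot--Carath\'eodory distance is denoted by $d$.

\section{The Darboux theorem for $r>1$}

In this section $r>1$ is fixed. Following the idea of M.~G\"unther for isometric embeddings \cite{gunther}, we rewrite the equation so that it loses no derivative. It then consists of substitution operators and of a continuous bilinear map, and the Omega lemma and the Inverse Function Theorem apply. This scheme is used for rough differential equations in \cite{cl}.

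We fix a finite atlas of $\Sigma$ and a subordinate partition of unity $(\chi_l)$. For $0<\eps\le1$, we set
\[
\|u\|_\eps:=\sum_l\|(\chi_lu)(\eps\,\cdot)\|_{C^r(\RR^{2n+1})},
\]
where each term is read in its chart. Tensors are measured through their components in these charts. Thus a derivative of order $m$ carries the weight $\eps^m$. The constants below do not depend on $\eps$. We have $\|uv\|_\eps\le C\|u\|_\eps\|v\|_\eps$.

\begin{lemma}[The Omega lemma, see \cite{amr,lo}]\label{lem:omega}
Let $a_\eps(p,Y)$ be smooth functions on $T\Sigma$ such that each derivative $(\eps\partial_p)^\alpha\partial_Y^\beta a_\eps$ is bounded on bounded sets, uniformly in $\eps$. Then $Y\mapsto a_\eps(\cdot,Y(\cdot))$ is differentiable for $\|\cdot\|_\eps$ on the ball $\|Y\|_\eps\le1$ of vector fields. Its derivative is bounded and Lipschitz there, uniformly in~$\eps$.
\end{lemma}

\begin{proof}
After a dilation of the charts, the chain rule gives $\|\partial_Y^\beta a_\eps(\cdot,Y)\|_\eps\le C_\beta$ on this ball. Taylor's formula in $Y$ and the product inequality give the result.
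\end{proof}

The next statement is the only place where $r>1$ is essential. It relies on the paraproducts of J.-M.~Bony \cite{bony81}.

\begin{proposition}\label{prop:split}
For each $\eps$, there are bilinear maps $B$ and $R$ on $C^r(\Sigma)\times C^r(\Sigma)$, with values in functions and $1$-forms of class $C^r$, such that
\[
u\,\dd v=\dd B(u,v)+R(u,v),\qquad
\|B(u,v)\|_\eps+\eps\|R(u,v)\|_\eps\le C\|u\|_\eps\|v\|_\eps .
\]
\end{proposition}

\begin{proof}
I) We first consider compactly supported functions on $\RR^{2n+1}$. Let $\mathsf S_j$, $j\ge0$, be the smooth Littlewood--Paley cut-off at frequency $2^j$. Set $\mathsf S_{-1}:=0$, $\mathsf D_j:=\mathsf S_j-\mathsf S_{j-1}$ and
\[
\mathsf T_av:=\sum_{j\ge0}\mathsf S_ja\,\mathsf D_jv,\qquad
\mathsf T'_av:=\sum_{j\ge0}\mathsf S_{j-1}a\,\mathsf D_jv .
\]
With $\sigma:=\min\{r-1,1/2\}$, we claim that
\begin{equation}\label{eq:para}
\|\mathsf T_av\|_{C^r}+\|\mathsf T'_av\|_{C^r}\le C\|a\|_{C^\sigma}\|v\|_{C^r}.
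\end{equation}
We treat $\mathsf T$, the proof for $\mathsf T'$ being the same. The derivatives of order $m$ of the $j$-th term are bounded by $C_m2^{j(m-r)}\|a\|_\infty\|v\|_{C^r}$. This gives \eqref{eq:para} if $r$ is not an integer. If $r$ is an integer and $|\alpha|\le r$, then
\[
\partial^\alpha\mathsf T_av=a\,\partial^\alpha v+\sum_j(\mathsf S_ja-a)\,\mathsf D_j\partial^\alpha v
+\sum_j\sum_{0<\beta\le\alpha}\binom\alpha\beta\partial^\beta\mathsf S_ja\;\partial^{\alpha-\beta}\mathsf D_jv .
\]
We have $\|\mathsf S_ja-a\|_\infty\le C2^{-j\sigma}\|a\|_{C^\sigma}$ and $\|\partial^\beta\mathsf S_ja\|_\infty\le C2^{j(|\beta|-\sigma)}\|a\|_{C^\sigma}$ for $\beta\neq0$. So the $j$-th term of each series is at most $C2^{-j\sigma}\|a\|_{C^\sigma}\|v\|_{C^r}$, and \eqref{eq:para} follows.

\step{II} Writing $\mathsf S_ju\,\dd\mathsf S_jv$ as a telescoping sum and letting $j\to\infty$, we get
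\[
u\,\dd v=\sum_j\big(\mathsf S_ju\,\dd\mathsf D_jv+\mathsf D_ju\,\dd\mathsf S_{j-1}v\big)
=\dd(\mathsf T_uv)+\big(\mathsf T'_{\dd v}u-\mathsf T_{\dd u}v\big).
\]
Since $\dd u$ and $\dd v$ belong to $C^\sigma$, this is the required decomposition for $\eps=1$. A dilation gives it for every $\eps$.

\step{III} On $\Sigma$, let $\chi'_l$ be supported in the $l$-th chart and equal to $1$ near the support of $\chi_l$. By II), $\chi_lu\,\dd v=\chi_lu\,\dd(\chi_l'v)=\dd B_l+R_l$ in this chart. Multiplying by $\chi'_l$ gives $\chi_lu\,\dd v=\dd(\chi'_lB_l)+(\chi'_lR_l-B_l\,\dd\chi'_l)$. We sum over $l$.
\end{proof}

\begin{theorem}\label{thm:above}
Let $r>1$.
\begin{enumerate}[label={\normalfont\roman*)},noitemsep]
\item For every contact form $\theta$ of class $C^r$ on $\Sigma$, there are a smooth contact form $\theta'$ and a $C^r$ diffeomorphism $E$ such that $E^*\theta'$ is a positive multiple of $\theta$.
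\item A contact form of class $C^r$ on any manifold has a Darboux chart of class $C^r$ around each point.
\item Let $(\theta_t)_{t\in[0,1]}$ be a path of contact forms on $\Sigma$, continuous in $C^r$. There are $C^r$ diffeomorphisms $\psi_t$, continuous in $t$ for the $C^1$ topology, such that $\psi_0=\mathrm{id}$ and $\psi_t$ maps $\ker\theta_0$ onto $\ker\theta_t$.
\end{enumerate}
\end{theorem}

\begin{proof}
I) We mollify the coefficients $\theta_i$ at scale $\eps$, in charts and with an even kernel. This gives $\theta^\eps=\sum_i\theta_i^\eps\,\dd y^i$, which tends to $\theta$ in $C^1$ and is thus contact for small $\eps$. Moreover,
\[
|\dD^m\theta_i^\eps|\le C_m\eps^{1-m}\quad(m\ge1),\qquad
\|\theta-\theta^\eps\|_\eps\le C\eps^{\min\{r,2\}}=o(\eps).
\]
For a vector field $Y$, set $F(p):=\exp_p(\eps Y(p))$ and
\[
U_i(Y):=\eps^{-1}(\theta_i^\eps\circ F-\theta_i^\eps),\qquad
V^i(Y):=\eps^{-1}(y^i\circ F-y^i).
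\]
Lemma~\ref{lem:omega} applies to $U_i$ and $V^i$. They vanish at $Y=0$, where their derivatives are $Y\mapsto\dd\theta_i^\eps(Y)$ and $Y\mapsto\dd y^i(Y)$. Expanding $F^*\theta^\eps=\sum_i(\theta_i^\eps+\eps U_i)\,\dd(y^i+\eps V^i)$ with Proposition~\ref{prop:split}, we find
\begin{gather*}
F^*\theta^\eps=\theta^\eps+\eps\cN(Y)+\dd h,\qquad
h:=\eps\sum_i\big(\theta_i^\eps V^i+\eps B(U_i,V^i)\big),\\
\cN(Y):=\sum_i\big(U_i\,\dd y^i-V^i\,\dd\theta_i^\eps+\eps R(U_i,V^i)\big).
\end{gather*}
The map $\cN$ has a uniformly Lipschitz derivative on $\|Y\|_\eps\le1$. Besides, $\cN(0)=0$, $\dD\cN(0)Y=\iota_Y\dd\theta^\eps$ and $\|h\|_\eps\le C\eps\|Y\|_\eps$.

\step{II} We solve for $Y$ and a function $\lambda$ the system
\begin{equation}\label{eq:system}
\cN(Y)+\lambda\theta=\eps^{-1}(\theta-\theta^\eps),\qquad\theta^\eps(Y)=0 .
\end{equation}
Its linear part is the bundle map $(Y,\lambda)\mapsto(\iota_Y\dd\theta^\eps+\lambda\theta,\theta^\eps(Y))$. This map is bounded for $\|\cdot\|_\eps$ and converges uniformly to $(\iota_Y\dd\theta+\lambda\theta,\theta(Y))$, which is invertible because $\theta$ is contact. Hence its inverse is bounded for $\|\cdot\|_\eps$ when $\eps$ is small. The Inverse Function Theorem then applies on a ball whose radius does not depend on $\eps$. It yields a solution with $\|Y\|_\eps+\|\lambda\|_\eps\to0$.

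Let $(\varphi_t)$ be the Reeb flow of $\theta^\eps$, and set $E(p):=\varphi_{-h(p)}(F(p))$. This map is of class $C^r$, and
\[
E^*\theta^\eps=F^*\theta^\eps-\dd h=(1-\eps\lambda)\theta .
\]
The Reeb field is bounded and its derivative is $O(1/\eps)$. Since $h=o(\eps)$, $\dd h=o(1)$ and $F\to\mathrm{id}$ in $C^1$, we have $E\to\mathrm{id}$ in $C^1$. So $E$ is a diffeomorphism for small $\eps$, which proves i).

\step{III} For ii), let $\theta^1$ be the affine Taylor polynomial of $\theta$ at the given point. By the smooth Darboux theorem, the germ of $\theta^1$ extends to a smooth contact form on the sphere. If $\chi$ is a standard cut-off around the point at a small scale, $\theta^1+\chi(\theta-\theta^1)$ is $C^1$-close to this extension, hence contact. We apply i) to it, and then the smooth Darboux theorem.

For iii), we also mollify in $t$, at a scale so small that the estimates of I) hold uniformly in $t$. The solution of \eqref{eq:system} is continuous in $t$, and gives diffeomorphisms $E_t$. The smooth Gray theorem provides an isotopy $(g_t)$ mapping $\ker\theta_0^\eps$ onto $\ker\theta_t^\eps$. We take $\psi_t:=E_t^{-1}\circ g_t\circ E_0$.
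\end{proof}

\begin{remark}
The exponent in ii) cannot be raised. If $F$ is a Darboux chart of class $C^{s}$ for $\theta_u$, then $\kappa=F^*\theta_*(\partial_z)$ and $(\det\dD F)^2=\kappa^{Q}\det\Omega(\dD^2u)$ are of class $C^{s-1}$. So is $\det\Omega(\dD^2u)$, and this fails for suitable $u\in C^{r+1}$ when $s>r$.
\end{remark}

\section{Quasisymmetric charts}

For a contact form $\theta$ on $\Sigma$ or on $\RR^{2n+1}$, we set
\[
\rho_\theta(p,p'):=|p'-p|+|\theta_p(p'-p)|^{1/2}.
\]
On bounded sets, $\rho_\theta$ changes only by bounded factors under a $C^2$ change of coordinates, or when $\theta$ is multiplied by a function bounded away from $0$ and $\infty$. The next lemma is the ball-box estimate \cite{gromov,bb}. We recall why $C^1$ is enough.

\begin{lemma}\label{lem:box}
On compact sets, $c\rho_\theta\le d_\theta\le C\rho_\theta$.
\end{lemma}

\begin{proof}
Along a curve $\gamma$ of length $\ell$ starting at $p$ and tangent to $\ker\theta$, we have $|\theta_p(\gamma')|\le C\ell|\gamma'|$. This gives the first inequality. For the second one, take local coordinates in which $\partial_z$ is transverse to $\ker\theta$. Lifting the segment $[x,x']$ to a curve tangent to $\ker\theta$, we go from $p$ to a point of the vertical line through $p'$, at distance at most $C\rho_\theta(p,p')^2$ from $p'$. The lift of a square of side $t$, in a suitable coordinate plane and with either orientation, moves this point vertically by $\pm t^2(a+o(1))$, with $a$ bounded away from $0$. By continuity, we reach $p'$ for some $t\le C\rho_\theta(p,p')$.
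\end{proof}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $F$ into a metric space, whose distance we also write $d$, is \emph{$\eta$-quasisymmetric} for $\rho$ if
\begin{equation}\label{eq:qs}
d(Fp,Fp')\le\eta\Big(\frac{\rho(p,p')}{\rho(p,p'')}\Big)\,d(Fp,Fp'')\quad\text{whenever }p\ne p''.
\end{equation}
By Lemma~\ref{lem:box}, quasisymmetry has the same meaning for $\rho_\theta$ and for $d_\theta$. On a connected set, one may always take for $\eta$ one of the functions $\eta_m(t):=m\max\{t^m,t^{1/m}\}$, $m\in\mathbb N$ \cite[Theorem~11.3]{heinonen}.

\begin{lemma}\label{lem:compact}
Let $\theta_k\to\theta$ uniformly on a bounded set, and let $F_k$ be embeddings of this set that are $\eta$-quasisymmetric for $\rho_{\theta_k}$. Assume that their images lie in a fixed compact metric space and have diameters bounded from below. Then a subsequence converges uniformly to an embedding which is $\eta$-quasisymmetric for $\rho_\theta$.
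\end{lemma}

\begin{proof}
Taking $p''$ far from $p$ in \eqref{eq:qs} gives $d(F_kp,F_kp')\le C\eta(C|p-p'|^{1/2})$, so the Arzel\`a--Ascoli theorem applies. The limit satisfies \eqref{eq:qs} and is not constant. By \eqref{eq:qs} again, it is injective with a continuous inverse.
\end{proof}

We now fix $\eta$ and $0<\eps\le1/10$, and set $Z:=\{|x|<1,\ |z|<1\}$. A potential $u$ is \emph{admissible} if it is smooth, $u=u_*$ for $|x|\ge3/4$, and $\sup|\dD^2u-M_*|<\eps$. An \emph{$\eta$-chart} of $u$ is an embedding $F:Z\to\HH^n$ which is $\eta$-quasisymmetric for $\rho_{\theta_u}$. Using a translation and a dilation of $\HH^n$, we normalise it so that $F(0)=0$ and $F(Z)$ has diameter~$1$.

As $u$ is smooth, an $\eta$-chart read in Darboux coordinates is locally a quasiconformal homeomorphism between open subsets of $\HH^n$. We may thus use the following classical facts.

\begin{proposition}[\cite{pansu,kr,mm,hk}]\label{prop:qc}
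Let $F=(f,g)$ be an $\eta$-chart of $u$, where $f$ takes its values in $\RR^{2n}$. Then $F$ and $F^{-1}$ belong locally to the horizontal Sobolev space $W^{1,Q}$ and preserve null sets. They are almost everywhere differentiable in the sense of Pansu, with invertible differentials. The matrix $A$ defined by $Av:=X_vf$ satisfies almost everywhere
\begin{equation}\label{eq:sympl}
A^\top JA=\kappa\,\Omega(\dD^2u)\quad\text{for some }\kappa\ne0,
\end{equation}
and the change of variables formula holds with the Jacobian
\[
\cJ=|\kappa\det A|=|\kappa|^{n+1}\sqrt{\det\Omega(\dD^2u)}.
\]
\end{proposition}

A point $p$ is \emph{good} if these conclusions hold at $p$ and $p$ is a Lebesgue point of $A$ and $\cJ$. The \emph{state} of $(u,F)$ at such a point is the pair
\[
(M,G):=\big(\dD^2u(x),\,A^\top A/|\kappa|\big).
\]
Applying \eqref{eq:qs} along the integral curves of $X_v$ and $X_{v'}$ gives $|Av|\le\eta(C)|Av'|$ for unit vectors $v,v'$, with $C$ depending only on $n$. With \eqref{eq:sympl}, we get $|A|^2\le L^2|\kappa|$ for some $L=L(n,\eta)$. In particular $|A|^Q\le C\cJ$.

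The state does not change when $F$ is composed with a dilation or with the isometry $(x,z)\mapsto(\bar x,-z)$, and these operations let us assume that $\kappa=1$ at a given point. So all the states belong to the compact set
\[
\cS:=\{(M,A^\top A):\ M\in\Sym,\ |M-M_*|\le\eps,\ A^\top JA=\Omega(M),\ |A|\le L\}.
\]
The matrices $A$ in this definition have uniformly bounded inverses.

\begin{lemma}\label{lem:weak}
Let $F_k$ and $F$ be $\eta$-charts of admissible potentials $u_k$ and $u$. Assume that $\nabla u_k\to\nabla u$ and $F_k\to F$ uniformly as $k\to\infty$ along a set of integers. Let $\varphi\in C_c^\infty(Z)$, $\xi\in\RR^{2n}\setminus\{0\}$ and $v\perp\xi$. Then
\begin{gather}
\int\varphi\cJ_k\to\int\varphi\cJ,\qquad\int\varphi A_k\to\int\varphi A,\label{eq:weak1}\\
\int\varphi\,e^{-ik\xi\cdot x}A_kv\to0,\qquad\int\varphi\,e^{-ik\xi\cdot x}\cJ_k\,\xi^\top A_k^{-1}\to0.\label{eq:weak2}
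\end{gather}
\end{lemma}

\begin{proof}
We have $\int\varphi\cJ_k=\int\varphi\circ F_k^{-1}$, where the integrand is extended by zero. If $y=F(p)$, degree theory shows that $y=F_k(p_k)$ for large $k$, with $p_k\to p$. If $y\notin F(Z)$, then $y\notin F_k(\operatorname{supp}\varphi)$ for large $k$. The first limit follows by dominated convergence.

Let $X^k_v$ be the vector fields associated with $u_k$. Then $\int\varphi A_kv=-\int f_kX^k_v\varphi$ for every $v$, which gives the second limit. If $v\perp\xi$, then $X^k_v$ annihilates $e^{-ik\xi\cdot x}$. The third integral is then $-\int e^{-ik\xi\cdot x}f_kX_v^k\varphi$, which tends to $0$ by the Riemann--Lebesgue lemma.

Finally, let $\psi\in C_c^\infty(Z)$, and let $X^k\psi$ be the row vector $v\mapsto X_v^k\psi$. The horizontal gradient of $\psi\circ F_k^{-1}$ has integral zero over $\HH^n$. Changing variables gives $\int\cJ_k\,(X^k\psi)A_k^{-1}=0$. With $\psi=\varphi e^{-ik\xi\cdot x}$, the last integral in \eqref{eq:weak2} is thus at most $Ck^{-1}\int_Z\cJ_k|A_k^{-1}|$. This tends to $0$, since $\cJ_k|A_k^{-1}|\le C|A_k|^{Q-1}\le C(1+\cJ_k)$ and $\int_Z\cJ_k\le C$.
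\end{proof}

\section{The bracket obstruction}

This section deals only with matrices. For $S,T\in\Sym$ and $\Lambda>0$, we consider the test function
\[
\Phi(M,G):=\tr(SG)+\tr(TM)-\Lambda|M-M_*|^2 .
\]
At a point $(M,G)$, we write $W:=\Omega(M)^{-1}$ and $\Pi:=T-2\Lambda(M-M_*)$. We define two linear forms on $\Sym$ by
\begin{equation}\label{eq:forms}
\mu(U):=2\tr(SGWU),\qquad P(U):=\tr(\Pi U)+2\tr(SGWJU).
\end{equation}
The associated quadratic forms on $\RR^{2n}$ are $\mu[\nu]:=\mu(\nu\nu^\top)$ and $P[\nu]:=P(\nu\nu^\top)$.

\begin{lemma}\label{lem:algebra}
There is a non-empty bounded open set $\mathcal O$ of positive definite matrices such that, for all $S\in\mathcal O$ and $(M,G)\in\cS$,
\begin{enumerate}[label={\normalfont\roman*)},noitemsep]
\item the quadratic form $\mu[\cdot]$ takes both signs;
\item there are $U,V\in\ker\mu$ such that $\tr(SG\,[WU,WV])\ne0$.
\end{enumerate}
\end{lemma}

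\begin{proof}
Write $G=A^\top A$ as in the definition of $\cS$, and set $B:=ASA^\top$ and $B_0:=(B+JBJ)/2$. The symmetric matrix $B_0$ anticommutes with $J$, and it vanishes only if $B$ commutes with $J$. A matrix of rank one does not commute with $J$. By compactness, $B_0\ne0$ for all our matrices $A$ once $S$ is close to a fixed rank one orthogonal projection. This defines $\mathcal O$.

Since $W=-A^{-1}JA^{-\top}$, we have $\mu[A^\top\nu]=-2\nu^\top BJ\nu=-2\nu^\top B_0J\nu$. The matrix $B_0J$ is symmetric, non-zero and has trace zero, which proves i).

The map $U\mapsto Y:=AWUA^{-1}$ is a bijection from $\Sym$ onto the Lie algebra $\{Y:Y^\top J+JY=0\}$, and $\mu(U)=2\tr(BY)$. Both $J$ and $JB_0$ belong to this Lie algebra, and $\tr(BJ)=\tr(BJB_0)=0$. Let $U$ and $V$ correspond to them. As $[J,JB_0]=-2B_0$, we get
\[
\tr(SG\,[WU,WV])=-2\tr(BB_0)=-2|B_0|^2\ne0 .\qedhere
\]
\end{proof}

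The next proof uses the principle that the conormal directions of a closed set are involutive, which goes back to J.-M.~Bony \cite{bony69} (see \cite[\S8.5]{hormander}). We derive the instance that we need from Alexandrov's theorem.

\begin{proposition}\label{prop:bracket}
Let $K\subset\cS$ be a compact set containing a point with $M=M_*$. There exist $S\in\mathcal O$, $T\in\Sym$ and $\Lambda>0$ such that $\Phi$ attains its maximum over $K$ at a unique point $(M,G)$, with $|M-M_*|<\eps/4$ and
\begin{equation}\label{eq:infinite}
\int_{\bS^{2n-1}}\frac{P[\nu]^2}{\mu[\nu]^2}\,\dd\nu=+\infty .
\end{equation}
\end{proposition}

\begin{proof}
I) We write $y=(M,G)$ and $w=(T,S)$, both in $\Sym\times\Sym$. Let $w$ range over the open set $\{|T|<1\}\times\mathcal O$. Comparing with a point where $M=M_*$, we see that any maximiser satisfies $\Lambda|M-M_*|^2\le C$. We fix $\Lambda$ so large that this forces $|M-M_*|<\eps/4$.

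The function $h(w):=\max_K\Phi$ is convex, and each maximiser is a subgradient of $h$ at $w$. On the set $\mathcal D$ of full measure where $h$ is differentiable, the maximiser is therefore unique and equal to $y(w):=\nabla h(w)$. Assume that the integral in \eqref{eq:infinite} is finite for every $w\in\mathcal D$.

\step{II} We claim that $P+c\mu=0$ for some real $c=c(w)$. First, $P[\cdot]$ vanishes at each zero of $\mu[\cdot]$ where the gradient of $\mu[\cdot]$ is not zero, because $\mu[\cdot]^{-2}$ is not integrable near such a point. By Lemma~\ref{lem:algebra}, there is $v$ with $\mu[v]>0$. Choose $c$ so that $P':=P+c\mu$ satisfies $P'[v]=0$. If $\mu[v']<0$, then $t\mapsto\mu[v'+tv]$ has two simple roots. They are roots of the affine function $t\mapsto P'[v'+tv]$, so $P'[v']=0$. Thus $P'[\cdot]$ vanishes on a non-empty open set, and $P'=0$.

\step{III} For $U\in\Sym$ and $c\in\RR$, consider the vector field
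\[
\mathcal Z_U(M,G):=(U,\ \alpha_U^\top G+G\alpha_U),\qquad\alpha_U:=W(J+c)U .
\]
Let $\mathbf N$ be the constant Hessian of $y\mapsto\Lambda|M-M_*|^2$, and $\pi:=\nabla_y\Phi=(\Pi,S)$. Since $\langle\pi,\mathcal Z_U\rangle=P(U)+c\mu(U)$, step II) reads
\begin{equation}\label{eq:conormal}
\langle\pi,\mathcal Z_U\rangle=0\quad\text{for }w\in\mathcal D,\ y=y(w),\ c=c(w),\ U\in\Sym .
\end{equation}
By Alexandrov's theorem \cite[Chapter~13]{rw}, there are $w_0\in\mathcal D$ and a symmetric operator $\mathbf H$ such that $y(w)=y(w_0)+\mathbf H(w-w_0)+o(|w-w_0|)$ for $w\in\mathcal D$. Near $w_0$, $c(w)=-P(U_1)/\mu(U_1)$ for a fixed $U_1$. So $c$ is also differentiable at $w_0$ along the dense set $\mathcal D$.

We differentiate \eqref{eq:conormal} at $w_0$ in a direction $\dot w$. From now on, the vector fields are taken with the fixed value $c=c(w_0)$. We get
\[
\langle\dot w-\mathbf N\mathbf H\dot w,\mathcal Z_U\rangle+\langle\pi,\dD\mathcal Z_U\,\mathbf H\dot w\rangle+\dot c\,\mu(U)=0 .
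\]
If $\mu(U)=0$, this means that $\mathcal Z_U=\mathbf Hw_U$, where $w_U:=\mathbf N\mathcal Z_U-(\dD\mathcal Z_U)^\top\pi$. For $U,V\in\ker\mu$, the symmetry of $\mathbf H$ gives $\langle w_V,\mathcal Z_U\rangle=\langle w_U,\mathcal Z_V\rangle$. As $\mathbf N$ is symmetric too,
\begin{equation}\label{eq:bracket}
\langle\pi,\ \dD\mathcal Z_V\,\mathcal Z_U-\dD\mathcal Z_U\,\mathcal Z_V\rangle=0 .
\end{equation}

\step{IV} The bracket in \eqref{eq:bracket} equals $(0,\Gamma^\top G+G\Gamma)$, where
\[
\Gamma=(\partial_U\alpha_V+\alpha_U\alpha_V)-(\partial_V\alpha_U+\alpha_V\alpha_U)
\]
and $\partial_U$ is the derivative in $M$ in the direction $U$. We have $\partial_UW=-W(JU+UJ)W$, and $W$ commutes with $J$. Hence
\[
\partial_U\alpha_V+\alpha_U\alpha_V=WU(c-J)W(c+J)V=(1+c^2)\,WUWV .
\]
So \eqref{eq:bracket} says that $(1+c^2)\tr(SG\,[WU,WV])=0$ for all $U,V\in\ker\mu$. This contradicts Lemma~\ref{lem:algebra}.
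\end{proof}

\section{The Darboux theorem for $r=1$}

We now show that the quasisymmetric distortion of the charts cannot be controlled by the $C^2$ norm of the potential. As in \cite{bk}, we superpose oscillations at separated scales and look at a point where the distortion is almost extremal. The use of a convexity defect to control the response to oscillations in many directions, which leads to a singular angular integral, also appears in \cite{suragan} for the Jacobian equation.

\begin{proposition}\label{prop:main}
For every $\eta$ and every $0<\eps\le1/10$, some admissible potential has no $\eta$-chart.
\end{proposition}

\begin{proof}
Assume that every admissible potential has an $\eta$-chart.

\step{I} \emph{Perturbations.} For an integer $j$, let $\Xi$ be the set of $\xi\in\mathbb Z^{2n}$ with $0<|\xi|\le j$. Let $N$ be its cardinality, and set $\nu_\xi:=\xi/|\xi|$, $\delta:=1/N$ and
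\[
\omega(x):=-\sqrt\delta\sum_{\xi\in\Xi}|\xi|^{-2}e^{i\xi\cdot x},\quad\text{so that}\quad
\dD^2\omega=\sqrt\delta\sum_{\xi\in\Xi}\nu_\xi\nu_\xi^\top e^{i\xi\cdot x}.
\]
The function $\omega$ is real and $\delta|\dD^2\omega|\le\sqrt\delta$. We take $j$ so large that $\sqrt\delta<\eps/4$.

Let $\chi$ and $\zeta$ be smooth cut-offs with values in $[0,1]$. The first is supported in $\{|x|<3/4\}$ and equals $1$ for $|x|\le1/2$. The second is supported in $\{|M-M_*|<\eps/2\}$ and equals $1$ for $|M-M_*|\le\eps/4$. For an admissible $u$, set
\[
u_k(x):=u(x)+\delta k^{-2}\chi(x)\,\zeta(\dD^2u(x))\,\omega(kx).
\]
Then $\dD^2u_k=\dD^2u+\delta\chi\,\zeta(\dD^2u)\,\dD^2\omega(kx)+O(1/k)$. Thus $u_k$ is admissible for large $k$, and $\nabla u_k\to\nabla u$ uniformly.

\step{II} \emph{A compact set of states.} We say that any pair $(u,F)$, with $F$ an $\eta$-chart of $u$, has depth $0$. It has depth $m+1$ if $F$ is the uniform limit, along a subsequence, of charts $F_k$ such that $(u_k,F_k)$ has depth $m$. By induction, depth $m+1$ implies depth $m$. By induction and Lemma~\ref{lem:compact}, every admissible potential has a chart of any given depth.

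Let $K^j_m\subset\cS$ be the closure of the set of states of the pairs of depth $m$, at good points with $|x|<1/2$. These compact sets decrease with $m$. Taking $u=u_*$, we see that each of them contains a point with $M=M_*$. Choose $m=m(j)$ such that the Hausdorff distance between $K^j_m$ and $K^j_{m+1}$ is at most $\delta^2$. Along a subsequence of $j$, these two sets converge to a compact set $K\subset\cS$, which contains a point with $M=M_*$.

Let $\Phi$ be given by Proposition~\ref{prop:bracket} for this $K$. \emph{From now on, the constants do not depend on $j$}, and $j$ is large. Set $\Phi_j:=\max_{K^j_m}\Phi$. There are a pair $(u,F)$ of depth $m+1$ and a good point $p_0=(x_0,z_0)$, $|x_0|<1/2$, whose state $(M_j,G_j)$ satisfies
\begin{equation}\label{eq:almost}
\Phi_j-C\delta^2\le\Phi(M_j,G_j)\le\Phi_j .
\end{equation}
As $j\to\infty$, this state tends to the unique maximiser of $\Phi$ over $K$. In particular $|M_j-M_*|<\eps/4$, and both cut-offs equal $1$ near $x_0$.

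Let $F_k\to F$, with $(u_k,F_k)$ of depth $m$. After composing all these maps with the same similarity, we have $\kappa(p_0)=1$. In steps III) to V), $j$ is fixed. We write $A:=A(p_0)$, $M:=M_j$ and $G:=G_j=A^\top A$, and we evaluate $W$, $\Pi$, $\mu$ and $P$ at $(M,G)$. We define $\Delta_k$ and $H_k$ by
\[
\dD^2u_k=M+\Delta_k,\qquad A_k=A(I+H_k).
\]

\step{III} \emph{Local means.} Let $(\varphi_t)_{t>0}$ be a standard family of non-negative mollifiers centred at $p_0$. For a sequence of functions with $|g_k|\le C(1+\cJ_k)$, set
\[
\mean{g}:=\lim_{t\to0}\lim_{k\to\infty}\int\varphi_tg_k,\qquad
\widehat g(\xi):=\mean{e^{-ik\xi\cdot x}g},
\]
where the limits are taken along fixed ultrafilters. They are finite by \eqref{eq:weak1}. This mean is linear and positive. The exponentials $e^{ik\xi\cdot x}$, $\xi\in\mathbb Z^{2n}$, are orthonormal for it, so that Bessel's inequality holds.

On the support of $\varphi_t$, we have $\Delta_k=\delta\dD^2\omega(kx)+O(t)$. So $|\Delta_k|\le2\sqrt\delta$ for small $t$, and
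\begin{equation}\label{eq:delta}
\mean{\Delta}=0,\qquad\mean{|\Delta|^2}=\delta^2,\qquad
\widehat\Delta(\xi)=\delta^{3/2}\nu_\xi\nu_\xi^\top\quad(\xi\in\Xi).
\end{equation}
Lemma~\ref{lem:weak} and the Lebesgue point property give $\mean{H}=0$ and $\mean{\cJ_k}=\cJ(p_0)$. They also give, for $\xi\in\Xi$,
\begin{equation}\label{eq:rankone}
\widehat H(\xi)=a_\xi\nu_\xi^\top\ \text{ for some }a_\xi\in\CC^{2n},\qquad
\nu_\xi^\top\,\widehat{\cJ_kA_k^{-1}}(\xi)=0 .
\end{equation}

\step{IV} \emph{The oscillation of the charts is of order $\delta$.} Set $|A|_S^2:=\tr(ASA^\top)$ and $b(M'):=\Phi_j-\tr(TM')+\Lambda|M'-M_*|^2$. Near $p_0$, the states of $(u_k,F_k)$ belong to $K^j_m$. Therefore
\[
e_k:=b(M+\Delta_k)|\kappa_k|-|A_k|_S^2\ge0\quad\text{almost everywhere near }p_0 .
\]
By \eqref{eq:almost}, $0\le b(M)-|A|_S^2\le C\delta^2$. In particular, $b$ lies between two positive constants within distance $2\sqrt\delta$ of $M$. On this set, $\beta:=\sqrt{\det\Omega}/b^{n+1}$ is smooth, bounded from below and has bounded derivatives. We have
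\begin{align}
D_k&:=\cJ_k-\beta(M+\Delta_k)|A_k|_S^Q\notag\\
&\phantom{:}=\beta(M+\Delta_k)\big((b(M+\Delta_k)|\kappa_k|)^{n+1}-|A_k|_S^Q\big)\ge c|\kappa_k|^ne_k,\label{eq:defect}
\end{align}
and $\cJ(p_0)-\beta(M)|A|_S^Q\le C\delta^2$. The uniform convexity of $|\cdot|_S^Q$ gives
\[
|A_k|_S^Q\ge|A|_S^Q+\ell(H_k)+c(|H_k|^2+|H_k|^Q)
\]
for a bounded linear form $\ell$. We multiply this by $\beta(M+\Delta_k)=\beta(M)+\dD\beta(M)\Delta_k+O(|\Delta_k|^2)$ and take the mean. The terms that are linear in $H_k$ or $\Delta_k$ disappear. The cross term $O(|H_k||\Delta_k|)$ is absorbed by Young's inequality. With \eqref{eq:delta}, we obtain
\[
\mean{D}+c\mean{|H|^2+|H|^Q}\le C\delta^2 .
\]
Hence $\mathcal E_k:=\delta^2+|\Delta_k|^2+|H_k|^2+|H_k|^Q$ satisfies $\mean{\mathcal E}\le C\delta^2$.

Relation \eqref{eq:sympl} for $F_k$ reads
\begin{equation}\label{eq:exact}
(I+H_k)^\top\Omega(M)(I+H_k)=\kappa_k\big(\Omega(M)+\Omega(\Delta_k)\big).
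\end{equation}
It shows that $|\kappa_k-1|\le C(|H_k|+|H_k|^2+|\Delta_k|)$. Where $\kappa_k<1/2$, we thus have $\mathcal E_k\ge c$. It follows that $|\kappa_k|=\kappa_k+O(\mathcal E_k)$ everywhere. It also follows that $e_k\le C\mathcal E_k$ where $|\kappa_k|<1/2$, while $e_k\le CD_k$ elsewhere by \eqref{eq:defect}. Consequently
\begin{equation}\label{eq:small}
\mean{e}\le C\delta^2,\qquad\sum_{\xi\in\Xi}|a_\xi|^2\le\mean{|H|^2}\le C\delta^2 .
\end{equation}

\step{V} \emph{Linearisation.} Fix $\xi\in\Xi$, and write $\nu=\nu_\xi$ and $a=a_\xi$. The Fourier coefficients of a term $O(\mathcal E_k)$ are $O(\delta^2)$. First,
\begin{align*}
\cJ(p_0)^{-1}\cJ_kA_k^{-1}A&=|\kappa_k|\,|\det(I+H_k)|\,(I+H_k)^{-1}\\
&=(\kappa_k+\tr H_k)I-H_k+O(\mathcal E_k).
\end{align*}
Indeed, this is a Taylor expansion when $H_k$ is small, and otherwise the left-hand side is $O(|H_k|^{Q-1})$. We take the Fourier coefficient and multiply by $\nu^\top$ on the left. By \eqref{eq:rankone}, the left-hand side vanishes and the two terms in $H$ cancel. Hence $\widehat\kappa(\xi)=O(\delta^2)$.

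Next, \eqref{eq:exact} gives
\[
H_k^\top\Omega(M)+\Omega(M)H_k=(\kappa_k-1)\Omega(M)+J\Delta_k+\Delta_kJ+O(\mathcal E_k).
\]
In terms of $a':=\Omega(M)a-\delta^{3/2}J\nu$, the Fourier coefficient of this identity is $a'\nu^\top-\nu a'^\top=O(\delta^2)$. Multiplying by $\nu$ gives $a'=\delta^{3/2}s_\xi\nu+O(\delta^2)$, where $s_\xi:=\delta^{-3/2}\nu^\top\Omega(M)a$. Therefore
\begin{equation}\label{eq:response}
\widehat H(\xi)=\delta^{3/2}W(J+s_\xi)\nu\nu^\top+O(\delta^2),\qquad
\frac1N\sum_{\xi\in\Xi}|s_\xi|^2\le C,
\end{equation}
where the last bound comes from \eqref{eq:small}.

Finally,
\[
e_k=b(M)\kappa_k-|A|_S^2-\tr(\Pi\Delta_k)-2\tr(SGH_k)+O(\mathcal E_k).
\]
Since $e_k\ge0$, we have $|\widehat e(\xi)|\le\mean{e}\le C\delta^2$. We insert \eqref{eq:delta} and \eqref{eq:response}, and divide by $\delta^{3/2}$. With the notation \eqref{eq:forms}, the result is
\[
P[\nu_\xi]+s_\xi\,\mu[\nu_\xi]=O(\sqrt\delta).
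\]
Thus $P[\nu_\xi]^2\le C(1+|s_\xi|^2)(\mu[\nu_\xi]^2+\delta)$, and
\begin{equation}\label{eq:sum}
\frac1N\sum_{\xi\in\Xi}\frac{P[\nu_\xi]^2}{\mu[\nu_\xi]^2+\delta}\le C .
\end{equation}

\step{VI} \emph{Conclusion.} Fix $t>0$. For large $j$, \eqref{eq:sum} remains true with $t$ in place of $\delta$. As $j\to\infty$, the directions $\nu_\xi$ become equidistributed on the sphere, and $P$ and $\mu$ converge to the forms attached to the maximiser of $\Phi$ over $K$. For these limit forms, $\int P^2/(\mu^2+t)\le C$ with $C$ independent of $t$. Letting $t\to0$ contradicts \eqref{eq:infinite}.
\end{proof}

\begin{theorem}\label{thm:endpoint}
In the space of contact forms of class $C^1$ on $\Sigma$, there is a dense $G_\delta$ set of forms $\theta$ such that no non-empty open subset of $(\Sigma,d_\theta)$ embeds quasisymmetrically into $\HH^n$. These forms have no Darboux chart of class $C^1$ at any point, and Gray's theorem fails in class $C^1$.
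\end{theorem}

\begin{proof}
The contact forms are an open subset of a Banach space. Let $(O_i)$ be a countable base of non-empty connected open subsets of $\Sigma$. Let $\mathcal A_{i,m}$ be the set of forms $\theta$ for which $O_i$ has an embedding into $\HH^n$ that is $\eta_m$-quasisymmetric for $\rho_\theta$. After normalising the embeddings, Lemma~\ref{lem:compact} shows that $\mathcal A_{i,m}$ is closed. By Baire's theorem, it suffices to show that it has empty interior.

Otherwise, its interior contains a smooth form $\theta$. By the smooth Darboux theorem and a dilation, there are coordinates on a part of $O_i$, covering $\{|x|\le1,|z|\le2\}$, in which $\theta=\kappa\theta_*$. Let $\vartheta(z)$ be a cut-off supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. For an admissible $u$, the form
\[
\theta':=\theta+\kappa\,\vartheta(z)(\theta_u-\theta_*)
\]
is at distance $O(\eps)$ from $\theta$ in $C^1$. It thus belongs to $\mathcal A_{i,m}$ when $\eps$ is small. On $Z$, we have $\theta'=\kappa\theta_u$, so $\rho_{\theta'}$ and $\rho_{\theta_u}$ are comparable uniformly in $u$. Hence all the admissible potentials have an $\eta$-chart for one and the same $\eta$. This contradicts Proposition~\ref{prop:main}.

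A Darboux chart of class $C^1$ would be locally bi-Lipschitz from $d_\theta$ to $d$. For the last assertion, join a smooth contact form to a nearby generic one by a segment. The two ends are not related by any $C^1$ diffeomorphism.
\end{proof}

\begin{corollary}\label{cor:jac}
There is $u\in C^2(\RR^{2n})$ with $|\dD^2u-M_*|\le1/10$ such that no bi-Lipschitz map $\phi$ defined near $0$ satisfies $\dD\phi^\top J\,\dD\phi=\Omega(\dD^2u)$ almost everywhere. For $n=1$, this equation is $\det\dD\phi=\Delta u$.
\end{corollary}

\begin{proof}
Let $u_m$ be given by Proposition~\ref{prop:main} with $\eps=1/(10m)$ and $\eta(t)=mt$. Take disjoint balls $B(x_m,t_m)$ converging to $0$, and set
\[
u(x):=u_*(x)+\sum_mt_m^2\,(u_m-u_*)\big((x-x_m)/t_m\big).
\]
This function is of class $C^2$. Suppose that $\phi$ exists. For large $m$, the maps $\phi_m(x):=t_m^{-1}(\phi(x_m+t_mx)-\phi(x_m))$ are uniformly bi-Lipschitz on the unit ball and solve the equation for $u_m$. The bounded form $\langle J\nabla u_m,\dd x\rangle-\frac12\langle J\phi_m,\dd\phi_m\rangle$ is then closed, hence equal to $\dd h_m$ for a Lipschitz function $h_m$ with $h_m(0)=0$.

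The maps $F(x,z):=(\phi_m(x),z+h_m(x))$ are uniformly bi-Lipschitz on $Z$ for the Euclidean distance, and $F^*\theta_*=\theta_{u_m}$ almost everywhere. Hence the function $p'\mapsto(\theta_*)_{Fp}(Fp'-Fp)-(\theta_{u_m})_p(p'-p)$ has gradient $O(|p'-p|)$, and it is $O(|p'-p|^2)$. So $F$ is bi-Lipschitz from $\rho_{\theta_{u_m}}$ to $d$, uniformly in $m$. For large $m$, this contradicts the choice of $u_m$.
\end{proof}

\section{The Kobayashi distance of convex domains}

Up to a translation, a bounded strongly convex domain of class $C^2$ in $\CC^{n+1}$ is a set $D_\gamma=\{\gamma<1\}$. Here $\gamma$ is positively homogeneous of degree~$2$, of class $C^2$ away from $0$, and $\dD^2\gamma$ is positive definite. These functions form an open convex subset $\mathcal G$ of $C^2(\bS^{2n+1})$.

We identify $\partial D_\gamma$ with $\bS^{2n+1}$ by radial projection. With $\dd^c\gamma(v):=\dd\gamma(iv)$, the complex tangent bundle becomes the kernel of the contact form
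\[
\theta[\gamma]_p:=\dd^c\gamma_p-\frac{\dd^c\gamma_p(p)}{2\gamma(p)}\,\dd\gamma_p .
\]
The map $\gamma\mapsto\theta[\gamma]$ is continuous from $C^s$ to $C^{s-1}$ for $s\ge2$.

We use two results of Z.~Balogh and M.~Bonk \cite[Corollary~1.3 and Theorem~1.4]{bb} on a bounded strictly pseudoconvex domain $D$ of class $C^2$, whose boundary carries the contact form $\theta$. First, the Kobayashi distance between $a$ and $a'$ differs by a bounded amount from
\begin{equation}\label{eq:bb}
2\log\frac{d_\theta(\bar a,\bar a')+\max\{h(a),h(a')\}}{\sqrt{h(a)h(a')}},
\end{equation}
where $h:=\operatorname{dist}(\cdot,\partial D)^{1/2}$ and $\bar a$ is a boundary point nearest to $a$. Second, $D$ is Gromov hyperbolic with boundary $\partial D$, and its visual distances are comparable to powers of $d_\theta$. A quasi-isometry between two such domains therefore induces a quasisymmetric homeomorphism between their boundaries \cite[Theorem~6.5]{bs}.

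\begin{theorem}\label{thm:kob}
Let $n\ge1$, and endow the bounded strongly convex domains of $\CC^{n+1}$ with their Kobayashi distance.
\begin{enumerate}[label={\normalfont\roman*)},noitemsep]
\item Each domain of class $C^s$, $s>2$, is roughly isometric to the ball.
\item Each quasi-isometry class is meagre in $\mathcal G$. In particular, a generic domain of class $C^2$ is not quasi-isometric to the ball, and there are uncountably many classes.
\end{enumerate}
\end{theorem}

\begin{proof}
I) We apply Theorem~\ref{thm:above}, with $r=s-1$, to the forms $\theta[(1-t)\gamma+t|\cdot|^2]$. We get a $C^1$ contact diffeomorphism $\psi$ from $\partial D_\gamma$ to the sphere, which is bi-Lipschitz for the Carnot--Carath\'eodory distances. Send a point $a$ close to $\partial D_\gamma$ to the point of the ball that lies over $\psi(\bar a)$ with the same value of $h$. Send the remaining compact part to the centre. By \eqref{eq:bb}, this map is a rough isometry.

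\step{II} We show that, for generic $\gamma$, no non-empty open subset of $\partial D_\gamma$ embeds quasisymmetrically into $\HH^n$. With $\Sigma=\bS^{2n+1}$, the sets $\{\gamma:\theta[\gamma]\in\mathcal A_{i,m}\}$ are closed. Suppose that one of them has non-empty interior, and take a smooth $\gamma$ in this interior.

Around a boundary point lying over $O_i$, there are holomorphic coordinates $(x,w)$ in which $\partial D_\gamma$ has the equation $\operatorname{Im}w=u_*(x)+O(|x|^3+|\operatorname{Re}w|^3)$ \cite{cm}. Cutting off the remainder at scale $t$ moves $\gamma$ by $O(t)$ in $C^2$. After a dilation $(x,w)\mapsto(\lambda x,\lambda^2w)$, we may thus assume that the part of $\partial D_\gamma$ over $O_i$ contains
\[
\{\operatorname{Im}w=u_*(x),\ |x|\le1,\ |\operatorname{Re}w|\le2\}.
\]
For an admissible $u$, we replace this piece by $\{\operatorname{Im}w=u_*+\vartheta(\operatorname{Re}w)(u-u_*)\}$. This moves $\gamma$ by $O(\eps)$ in $C^2$, and the new complex tangent bundle over $Z$ is $\ker\theta_u$. The radial projection of this graph has $C^2$ bounds that are uniform in $u$, as does its inverse. As in the proof of Theorem~\ref{thm:endpoint}, all the admissible potentials then have an $\eta$-chart for the same $\eta$, which is impossible.

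\step{III} Fix a domain $D'$. Its quasi-isometry class is contained in $\bigcup_m\mathcal Q_m$, where $\mathcal Q_m$ is the set of $\gamma$ for which some homeomorphism from $\bS^{2n+1}$ onto $\partial D'$ is $\eta_m$-quasisymmetric for $\rho_{\theta[\gamma]}$. This set is closed by Lemma~\ref{lem:compact}, since a uniform limit of such maps is onto.

If $\mathcal Q_m$ had non-empty interior, it would contain a smooth $\gamma_1$ and a $\gamma_2$ which is generic in the sense of II). Then $\partial D_{\gamma_2}$ would be quasisymmetric to $\partial D_{\gamma_1}$, which is locally bi-Lipschitz to $\HH^n$. This contradicts II). So each class is meagre, and by Baire's theorem countably many classes cannot cover $\mathcal G$.
\end{proof}

\end{document}
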